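\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\fy}{\varphi}
\newcommand{\e}{\epsilon}
\newcommand{\les}{\lesssim}

\title[Exterior wave maps in all dimensions]{Soliton resolution for exterior wave maps in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite energy equivariant wave maps on the exterior of the unit ball in $\R^d$, with a Dirichlet boundary condition and a rotationally symmetric target. We prove soliton resolution in every dimension $d\ge2$ and every equivariance class. If $d\ge3$, each solution scatters to the unique harmonic map of its degree. If $d=2$, each solution decouples, continuously in time, into a linear wave and a finite chain of expanding harmonic spheres. The theorem of Kenig, Lawrie, Liu and Schlag is the case of $d=3$ and the round sphere. For $d\ge3$ and compact targets we also prove a global space-time estimate whose constant is polynomial in the energy. The main step is a rigidity theorem for solutions without radiation. Its proof does not use channels of energy, and the parity of the dimension plays no role.
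\end{abstract}

\maketitle

\section{Introduction}

This paper determines the long time behavior of finite energy equivariant wave maps
\[
U:\R\times(\R^d\setminus B(0,1))\to\mathcal M,\qquad d\ge2,
\]
that is, of formal critical points of $\frac12\iint(|\nabla_xU|^2-|\p_tU|^2)\,dx\,dt$. The target has the metric $d\psi^2+g(\psi)^2d\omega^2$, and the boundary of the ball is sent to the pole $\psi=0$. In the equivariance class $\ell\in\{1,2,\dots\}$, the angular part of $U$ is a fixed eigenmap of $\Sp^{d-1}$ with eigenvalue $\kappa:=\ell(\ell+d-2)$. With $F:=\frac\kappa2g^2$ and $f:=F'$, the radial part solves
\begin{equation}\label{wm}
\begin{aligned}
&\psi_{tt}-\psi_{rr}-\frac{d-1}{r}\psi_r+\frac{f(\psi)}{r^2}=0,\qquad r\ge1,\\
&\psi(t,1)=0,\qquad \vec\psi(0)=(\psi_0,\psi_1),
\end{aligned}
\end{equation}
where $\vec\psi=(\psi,\psi_t)$. We assume throughout:
\begin{itemize}
\item[(G1)] $g\in C^\infty(\R)$ is odd, and $g'^2=1$ and $g''=0$ at each zero of $g$.
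\item[(G2)] If $d=2$, then $\int_0^\infty|g|=\infty$.
\end{itemize}
Every smooth complete rotationally symmetric target satisfies (G1). For a compact target $g$ is periodic, and (G2) is automatic. For a noncompact surface (G2) means infinite area. The round sphere is $g=\sin$.

The conserved energy is
\[
\E(\vec\psi)=\int_1^\infty e\,r^{d-1}dr,\qquad e:=\frac12(\psi_t^2+\psi_r^2)+\frac{F(\psi)}{r^2}.
\]
If it is finite, then $m:=\psi(t,\infty)$ exists, is a zero of $g$, and does not depend on $t$. For the sphere $m=n\pi$, where $n$ is the degree. We measure differences of solutions in the norm
\[
\|(\fy_0,\fy_1)\|_{\HH(I)}^2:=\int_I\Big(\fy_1^2+(\p_r\fy_0)^2+\frac{\fy_0^2}{r^2}\Big)r^{d-1}dr,\qquad \HH:=\HH([1,\infty)).
\]
For $d\ge3$ this is equivalent to the $\dot H^1\times L^2$ norm. Radiation is described by the linear equation
\begin{equation}\label{lin}
\fy_{tt}-\fy_{rr}-\frac{d-1}{r}\fy_r+\frac{\kappa}{r^2}\fy=0,\qquad r\ge1,\qquad\fy(t,1)=0.
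\end{equation}

The harmonic maps are reviewed in Section~\ref{sec:hm}. For $d\ge3$ there is exactly one finite energy stationary solution $Q$ of \eqref{wm} with $Q(\infty)=m$. For $d=2$ the only finite energy stationary solution is $0$. Its role is taken by the \emph{bubbles}, the nonconstant finite energy stationary solutions on $(0,\infty)$. A bubble joins two consecutive zeros of $g$. We fix its scale by requiring that its value at $r=1$ be their midpoint.

The model with $d=3$ and $g=\sin$ comes from \cite{BSSS}. Bizo\'n, Chmaj and Maliborski \cite{BCM} conjectured that all its solutions relax to $Q$. For $\ell=1$ this was proved by Lawrie and Schlag \cite{LS} in degree zero, and by Kenig, Lawrie and Schlag \cite{KLS} in all degrees. Kenig, Lawrie, Liu and Schlag \cite{KLLS} proved it for all $\ell$. Related theorems in three dimensions are due to Rodriguez \cite{Ro} for wormholes, to Duyckaerts and Yang \cite{DY} for power nonlinearities outside a ball, and to Jeong \cite{Je} for the Skyrme model. The proofs in \cite{KLS,KLLS,Ro,DY,Je} rest on channel of energy estimates for free waves in odd dimensions. For \eqref{wm} the relevant dimension is $2\ell+d$, and these estimates fail when it is even \cite{CKS}.

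On the plane without an obstacle, resolution along a sequence of times is due to C\^ote \cite{Co} and to Jia and Kenig \cite{JK}. Resolution in continuous time was proved by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $\ell=1$, and by Jendrej and Lawrie \cite{JL} for all $\ell$. Expanding chains of bubbles on the two-dimensional wormhole were studied formally and numerically in \cite{BJM}. We know of no earlier resolution theorem for \eqref{wm} with $d\ne3$. Our main result covers all dimensions.

\begin{thm}\label{main}
Let $d\ge2$ and $\ell\ge1$. For all finite energy data with $\psi_0(1)=0$ and $\psi_0(\infty)=m$, the problem \eqref{wm} has a unique global solution. There is a solution $\vec\fy_L(t)\in\HH$ of \eqref{lin} for which the following holds as $t\to\infty$.
\begin{enumerate}
\item If $d\ge3$, then $\vec\psi(t)=(Q,0)+\vec\fy_L(t)+o_\HH(1)$.
\item If $d=2$, there are an integer $N\ge0$, zeros $0=m_0,m_1,\dots,m_N=m$ of $g$, bubbles $Q_j$ joining $m_{j-1}$ to $m_j$, and continuous functions $\la_j(t)$ with
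\[
1\ll\la_1(t)\ll\dots\ll\la_N(t)\ll t,
\]
such that
\[
\vec\psi(t)=\sum_{j=1}^N\big(Q_j(\cdot/\la_j(t))-m_{j-1},\,0\big)+\vec\fy_L(t)+o_\HH(1).
\]
\end{enumerate}
\end{thm}

Here $a\ll b$ means $a/b\to0$. The same statements hold as $t\to-\infty$. For the sphere, the sum in (2) is $\sum_j2\iota_j\arctan((r/\la_j)^\ell)$, with signs $\iota_j$ that add up to the degree. Thus bubbles are always present in nonzero degree. We do not determine which chains occur, or how fast they expand.

Our second result makes the relaxation quantitative. It appears to be new also in the setting of \cite{KLLS}, where the argument by contradiction gives no explicit bound.

\begin{thm}\label{quant}
Let $d\ge3$ and let $g$ be periodic. There are constants $C,M$, depending only on $d,\ell,g$, such that every solution of \eqref{wm} with finite energy $\E$ satisfies
\[
\sup_{r\ge1}\ r^{d-1}\!\int_\R\Big(\psi_t^2+(\psi-Q)_r^2+\frac{(\psi-Q)^2}{r^2}\Big)dt\le C(1+\E)^M\big(\E-\E(Q,0)\big).
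\]
\end{thm}

In particular, the set of times at which $\|\vec\psi(t)-(Q,0)\|_{\HH([1,\rho])}\ge\delta$ has measure at most $C\rho\,\delta^{-2}(1+\E)^{M+1}$. We do not know whether one can take $M=0$.

We now outline the proofs. In Section~\ref{sec:cc} we write the solution in terms of its incoming and outgoing radiation fields. This shows that every limit of late time translates and dilates of $\psi$ is \emph{non-radiative}. Sections~\ref{sec:ext} and~\ref{sec:rig} prove that such limits are stationary. The basic observation is that a high time derivative of a non-radiative solution is controlled by the nonlinearity alone. For $d\ge3$ this is enough. For $d=2$ it gives spatial decay. We then use a monotonicity formula on light cones whose vertex is sent to $t=-\infty$, and again to $t=+\infty$. This forces the virial functional to vanish, with no modulation analysis. Theorems~\ref{main} and~\ref{quant} are proved in Sections~\ref{sec:pf} and~\ref{sec:q}.

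Several ideas come from earlier work. Radiation fields go back to Friedlander \cite{Fr}, and the link between soliton resolution and non-radiative solutions is due to Duyckaerts, Kenig and Merle \cite{DKM}. The papers \cite{DY,Je} also extract the radiation directly, without constructing a minimal counterexample. Proposition~\ref{decay} parallels the asymptotics found by Collot, Duyckaerts, Kenig and Merle \cite{CDKM} for critical wave equations. The multiplier in Section~\ref{sec:mono} is classical for planar wave maps, see \cite{ST}. Chen, Holmer and Shen \cite{CHS} use an argument at both ends of time to prove a rigidity theorem for the quintic equation. The multipliers in Section~\ref{sec:neck} are those of \cite{JK}. None of the theorems of these papers is used in our proofs.

\section{Preliminaries}

We write $D=r\p_r$, and $\p$ stands for $\p_t$ or $\p_r$. The energy on a set $I$ is $\E(\vec\psi;I)$. Until Section~\ref{sec:q}, implicit constants may depend on the solution.

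\subsection{The Cauchy problem}
Put $\al:=(d-2)/2$. If $d\ge3$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{strauss}
|\psi(r)-m|\le C\E^{1/2}r^{-\al}.
\end{equation}
If $d=2$, then $\ell\,\big|\int_{\psi(a)}^{\psi(b)}|g|\big|\le\E(\vec\psi;[a,b])$, so by (G2) $\psi$ is bounded in terms of $\E$. Since $g'$ is bounded on the range of $\psi$, we also have
\begin{equation}\label{gsmall}
g(\psi(r))^2\les\E(\vec\psi;[r,2r])\qquad(d=2).
\end{equation}
In all cases $r^\al(\psi-m)$ is bounded and $\vec\psi-(m,0)\in\HH$.

The norm of $\HH$ controls the $L^\infty$ norm. Also $\fy\mapsto r^{-2}f(m+\fy)$ is Lipschitz from the first component of $\HH$ to $L^2(r^{d-1}dr)$, with a constant depending only on the $L^\infty$ norm. The energy estimate for \eqref{lin} and the contraction principle therefore give a unique global solution $\vec\psi\in C(\R;(m,0)+\HH)$.

With $q:=e-2F/r^2$, the following identities hold in distributions, by approximation with smooth solutions:
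\begin{align}
\p_t(r^{d-1}e)&=\p_r(r^{d-1}\psi_t\psi_r),\label{en}\\
\p_t(r^d\psi_t\psi_r)&=\p_r(r^dq)-r^{d-1}\Big(\frac d2\psi_t^2-\frac{d-2}2\psi_r^2-(d-2)\frac F{r^2}\Big).\label{mom}
\end{align}
The first implies
\begin{equation}\label{fs}
\E(\vec\psi(t);[a+|t|,b-|t|])\le\E(\vec\psi(0);[a,b]),\qquad 1\le a<b\le\infty.
\end{equation}

\subsection{Harmonic maps}\label{sec:hm}
In the variable $s=\log r$, a stationary solution satisfies $\psi''+(d-2)\psi'=f(\psi)$. The quantity $\Lambda:=\frac12\psi'^2-F(\psi)$ obeys $\Lambda'=-(d-2)\psi'^2$.

\begin{lemma}\label{hm}
Let $d\ge3$ and $g(m)=0$. There is $p\in C^\infty(\R)$ with
\[
p(m)=0,\quad p'(m)=-(\ell+d-2),\quad p\,(p'+d-2)=f,\quad p^2\ge2F,
\]
such that the finite energy stationary solutions on $[1,\infty)$ with limit $m$ are the solutions of $DQ=p(Q)$. Exactly one of them has $Q(1)=0$.
\end{lemma}

\begin{proof}
The point $(m,0)$ of the phase plane is a saddle with eigenvalues $\ell$ and $-(\ell+d-2)$. On each branch of its stable manifold, $\Lambda$ decreases strictly to $0$. So $\psi'^2>2F\ge0$ there, and $|\psi'|$ stays bounded below as $s$ decreases. Each branch is therefore a graph over a half-line, and together they form the graph of $p$. Orbits on this graph converge exponentially at the rate $\ell+d-2$, so they have finite energy. Conversely, a finite energy solution with limit $m$ has $\psi'\to0$ along a sequence. Since $\Lambda$ is monotone, $\psi'\to0$, and the solution lies on the stable manifold.
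\end{proof}

If $d=2$, then $\Lambda$ is constant, and finite energy forces $\Lambda=0$. Hence $D\psi=\pm\ell g(\psi)$. On $[1,\infty)$ with $\psi(1)=0$ this gives $\psi\equiv0$. On $(0,\infty)$ it gives a constant zero of $g$, or a dilate of a bubble. A bubble is strictly monotone and converges to its end values at the rates $r^{\pm\ell}$. Its energy is $\ell\int|g|$, the integral being taken over its range.

\subsection{Reduction to an equation in the plane}
Set $k:=\ell+\al$ and $u:=r^\al(\psi-m)$. Then $u$ is bounded, and
\begin{equation}\label{ueq}
r^2u_{tt}-D^2u+k^2u=\NN(r,u):=r^\al\NN_0(r^{-\al}u),
\end{equation}
where $\NN_0(\fy):=\kappa\fy-f(m+\fy)$. By (G1), $\NN_0(\fy)=\fy^3\widetilde\NN(\fy)$ with $\widetilde\NN$ smooth. Thus, for $r\ge1$ and bounded $u$,
\begin{equation}\label{Nb}
|\NN(r,u)|\les r^{-2\al}|u|^3,\qquad|\p_u^i\NN(r,u)|\les_ir^{-2\al}.
\end{equation}
The function $z:=\sqrt r\,u=r^{(d-1)/2}(\psi-m)$ solves
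\begin{equation}\label{zeq}
z_{tt}-z_{rr}=H:=r^{-3/2}\big(\NN(r,u)-(k^2-\tfrac14)u\big),\qquad|H|\les r^{-3/2}|u|.
\end{equation}

\section{Radiation fields and compactness}\label{sec:cc}

\subsection{Radiation fields}

\begin{lemma}
There are $G_\pm\in L^2(\R)$ such that
\begin{equation}\label{rad}
(\p_t\mp\p_r)z(t,r)=G_\pm(t\mp r)\mp\int_r^\infty H(t\pm(\rho-r),\rho)\,d\rho.
\end{equation}
\end{lemma}

\begin{proof}
The integral is $O(r^{-1/2})$. After moving it to the left side, we get an expression that is annihilated by $\p_t\pm\p_r$, hence a function $G_\pm$ of $t\mp r$. It satisfies
\[
G_\pm(t\mp r)=r^{(d-1)/2}(\psi_t\mp\psi_r)+O(r^{-1/2}).
\]
Letting $t\to\pm\infty$, we see that $\int G_\pm^2\le4\E$ over every bounded interval.
\end{proof}

By continuity, \eqref{rad} holds in $L^2_{\rm loc}(dr)$ for each $t$. It also defines $\p z(\cdot,r)\in L^2_{\rm loc}(dt)$ for each $r$.

\begin{lemma}\label{free}
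For each $G\in L^2(\R)$ there is a solution $\vec\fy_L(t)\in\HH$ of \eqref{lin} such that
\[
r^{\frac{d-1}2}\big(\p_t\fy_L,\ \p_r\fy_L,\ \fy_L/r\big)-\tfrac12\big(G(t-r),\,-G(t-r),\,0\big)\to0
\]
in $L^2([1,\infty),dr)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Suppose $G=2\xi'$ with $\xi\in C_c^\infty(\R)$. For large $t$, the function $r^{-(d-1)/2}\xi(t-r)$ solves \eqref{lin} up to an error of size $O(t^{-2})$ in $L^2(r^{d-1}dr)$. Duhamel's formula from $t=\infty$ gives $\fy_L$. Its conserved energy equals $\frac14\|G\|_2^2$, and is comparable to $\|\vec\fy_L(t)\|_\HH^2$ uniformly in $t$. Such $G$ are dense in $L^2$, and the lemma follows.
\end{proof}

\subsection{Compactness}
By a \emph{limit equation} we mean \eqref{ueq} on $\R\times I$, where $I=[1,\infty)$ or $I=(0,\infty)$. If $I=(0,\infty)$ and $d\ge3$, we replace $\NN$ by $0$. A $C^1$ distributional solution of a limit equation is \emph{non-radiative} if $u$ and $r\p u$ are bounded. Integrating along characteristics, we see that a bounded solution is non-radiative exactly when \eqref{rad} holds with $G_\pm=0$.

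\begin{prop}\label{cpt}
Let $\psi$ be a finite energy solution of \eqref{wm}, and put
\[
u_n(t,r):=u(t_n+\mu_nt,\mu_nr).
\]
Assume either that $\mu_n\equiv1$ and $t_n\to\infty$, or that $\mu_n\to\infty$. Let $I=[1,\infty)$ in the first case and $I=(0,\infty)$ in the second. Then a subsequence of $u_n$ converges locally uniformly on $\R\times I$ to a non-radiative solution $u_\infty$ of the limit equation. Moreover:
\begin{enumerate}
\item If $t_n/\mu_n\to\infty$, then $\p u_n(0,\cdot)\to\p u_\infty(0,\cdot)$ in $L^2_{\rm loc}(I)$.
\item If $d=2$, the energy of $m+u_\infty$ on $I$ is at most $\E$ at each time.
\end{enumerate}
\end{prop}

\begin{proof}
The function $z_n=\sqrt r\,u_n$ satisfies \eqref{rad} with
\[
G_{\pm,n}(x)=\mu_n^{1/2}G_\pm(t_n+\mu_nx),\qquad H_n=r^{-3/2}\big(\NN(\mu_nr,u_n)-(k^2-\tfrac14)u_n\big).
\]
In both cases $G_{\pm,n}\rightharpoonup0$ in $L^2$, so the primitives $\int_0^xG_{\pm,n}$ tend to zero locally uniformly. Since $|H_n|\les r^{-3/2}$, the functions
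\[
z_n-\frac12\int_0^{t-r}G_{+,n}-\frac12\int_0^{t+r}G_{-,n}
\]
have derivatives of size $O(r^{-1/2})$. The Arzel\`a--Ascoli theorem gives a limit $u_\infty$. By \eqref{Nb} and dominated convergence, the integrals in \eqref{rad} converge pointwise and locally boundedly. So $\sqrt r\,u_\infty$ satisfies \eqref{rad} for the limit equation, with $G_\pm=0$. In particular it is $C^1$.

The same formula shows that $\p z_n(t,\cdot)$ converges weakly in $L^2_{\rm loc}(I)$ for each $t$. This gives (2), because the planar energy is scale invariant. If $t_n/\mu_n\to\infty$, then $G_{\pm,n}\to0$ strongly in $L^2_{\rm loc}$, which gives (1).
\end{proof}

\section{Exterior estimates for non-radiative solutions}\label{sec:ext}

For $1\le L\le\infty$, let
\[
\Gamma_L(R):=\{(t,r):r\ge R,\ |t|\le Lr\}.
\]
If $(t,r)\in\Gamma_L(R)$ and $\rho\ge r$, then $\Gamma_L(R)$ contains $(t,\rho)$ and $(t\pm(\rho-r),\rho)$. In the next lemma $\|v\|_\sigma:=\sup_{\Gamma_L(R)}r^\sigma|v|$.

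\begin{lemma}\label{ext}
Let $v\in C^1$ solve $r^2v_{tt}-D^2v+k^2v=S$ on $\R\times[R,\infty)$. Assume that $S$ is continuous and that $v$, $r\p v$ and $S$ are bounded.
\begin{enumerate}
\item[(a)] If $\sigma>-\frac12$, then $\|r\p v\|_\sigma\le C(\sigma,k)(\|v\|_\sigma+\|S\|_\sigma)$.
\item[(b)] If $\sigma>k$ and $\|v\|_\sigma<\infty$, then $\|v\|_\sigma\le(\sigma^2-k^2)^{-1}\|S\|_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\p(\sqrt r\,v)=O(r^{-1/2})$, the function $\sqrt r\,v$ satisfies \eqref{rad} with $G_\pm=0$ and $H=r^{-3/2}(S-(k^2-\frac14)v)$. Hence on $\Gamma_L(R)$
\[
|\p(\sqrt r\,v)|\le\frac{r^{-\sigma-1/2}}{\sigma+\frac12}\Big(\|S\|_\sigma+(k^2-\tfrac14)\|v\|_\sigma\Big).
\]
This proves (a). In case (b), $\sqrt r\,v\to0$ as $r\to\infty$. Integrating in $r$ from infinity gives
\[
(\sigma^2-\tfrac14)\|v\|_\sigma\le\|S\|_\sigma+(k^2-\tfrac14)\|v\|_\sigma.\qedhere
\]
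\end{proof}

\begin{lemma}\label{smooth}
A non-radiative solution is smooth, and for each $j\ge0$
\[
|\p_t^ju|+r|\p_r\p_t^ju|\le C_jr^{-j}\qquad\text{on }\R\times I.
\]
\end{lemma}

\begin{proof}
Suppose that $\p_t^iu$ is continuous and $O(r^{-i})$ for $i\le j$. Then $\p_t^jH$ is continuous and $O(r^{-j-3/2})$. We may differentiate \eqref{rad} $j$ times in $t$, and we find that $\p_t^j\p z$ is continuous and $O(r^{-j-1/2})$. This closes the induction. The remaining $r$-derivatives are given by the equation.
\end{proof}

Thus Lemma~\ref{ext} applies to $v=\p_t^ju$ and $S=\p_t^j[\NN(r,u)]$.

\section{Rigidity argument}\label{sec:rig}

\begin{thm}[Rigidity]\label{rigid}
Let $u$ be a non-radiative solution of a limit equation on $\R\times I$. If $d=2$, assume also that the energy of $\psi=m+u$ on $I$ is bounded uniformly in time, and that $\psi(t,1)=0$ when $I=[1,\infty)$. Then $u_t\equiv0$.
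\end{thm}

\subsection{Rigidity argument. Step I: the case $d\ge3$}
Fix an integer $J>k$, and let $A(r):=\sup_t|\p_t^Ju(t,r)|$. By Lemma~\ref{smooth}, $r^JA(r)$ is bounded. Since $u$ is bounded, the Landau--Kolmogorov inequality on $\R$ gives $|\p_t^iu|\les A(r)^{i/J}$ for $1\le i\le J$. The chain rule and \eqref{Nb} then give
\[
|\p_t^J[\NN(r,u)]|\les r^{-2\al}A(r),\qquad r\ge1.
\]
By Lemma~\ref{ext}(b) with $L=\infty$ and $\sigma=J$,
\[
\sup_{r\ge R}r^JA(r)\les R^{-2\al}\sup_{r\ge R}r^JA(r).
\]
Since $\al>0$, we can fix $R$ so large that $A=0$ on $[R,\infty)$. For $r\ge R$ the function $u(\cdot,r)$ is then a bounded polynomial, so it is constant.

For $r<R$, let $B(r):=\sup_t|z_t(t,r)|$. Differentiating \eqref{rad} in $t$ gives $|\p_rz_t|\les\int_r^RB(\rho)\rho^{-2}d\rho$. Since $z_t(t,R)=0$, it follows that $B(r)\les\int_r^RB(\rho)\,d\rho/\rho$. By Gronwall's inequality $B=0$. This proves Theorem~\ref{rigid} for $d\ge3$.

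\subsection{Rigidity argument. Step II: spatial decay for $d=2$}
Now $k=\ell$ is an integer and $\NN(r,u)=\NN_0(u)$. The limit $\psi(0,\infty)$ exists and is a zero of $g$. We rename it $m$, and redefine $u=\psi-m$ and $\NN_0$ accordingly. The solution remains non-radiative.

\begin{prop}\label{decay}
For each finite $L\ge1$ we have $|u|+r|\p u|\le C_Lr^{-3/4}$ on $\Gamma_L(1)$.
\end{prop}

The linear equation has solutions $t^jr^{-k}+\cdots$, $0\le j\le k$, which are polynomials in $t$. Those with $j<k$ are $O(r^{-1})$ on $\Gamma_L(1)$. The one with $j=k$ does not decay, and the main point is to exclude it. Fix $L$, and for $r\ge1$ define
\begin{gather*}
\e(r):=\sup_{(t,\rho)\in\Gamma_L(r)}(r/\rho)^{1/4}|u(t,\rho)|,\qquad\e_0(r):=\sup_{|t|\le r/2}|u(t,r)|,\\
y_j(r):=r^j\p_t^ju(0,r).
\end{gather*}

\begin{lemma}\label{taylor}
For $|t|\le Lr$, and with constants independent of $L$,
\begin{align}
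r|\p u|&\les\e(r),\qquad r^j|\p_t^j\NN_0(u)|\les_j\e(r)^3\quad(j\ge0),\label{t1}\\
r^j|\p_t^ju|&\les_j\e(r)^3\quad(j\ge k+1).\label{t2}
\end{align}
Consequently
\begin{equation}\label{t3}
\Big|u(t,r)-\sum_{j=0}^k\frac{y_j(r)}{j!}\Big(\frac tr\Big)^j\Big|\les\Big|\frac tr\Big|^{k+1}\e(r)^3.
\end{equation}
\end{lemma}

\begin{proof}
We work at points $(t,\rho)\in\Gamma_L(r)$, and claim that
\[
\rho^j|\p_t^ju|\les_j\e(r)(\rho/r)^{1/4}.
\]
For $j=0$ this is the definition of $\e$. Suppose it holds up to order $j$. By Lemma~\ref{smooth}, the functions $\rho^i\p_t^i(u^2\widetilde\NN(u))$ are bounded. So $\rho^j\p_t^j\NN_0(u)$ obeys the same bound as $\rho^j\p_t^ju$. Lemma~\ref{ext}(a) with $\sigma=j-\frac14$ now gives this bound for $\rho^{j+1}\p\p_t^ju$, and the claim follows.

Applying the claim to three factors of $\NN_0(u)=u^3\widetilde\NN(u)$, we get
\[
\rho^j|\p_t^j\NN_0(u)|\les_j\e(r)^3(\rho/r)^{3/4}.
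\]
If $j\ge k+1$, Lemma~\ref{ext}(b) with $\sigma=j-\frac34>k$ gives this last bound for $\rho^j|\p_t^ju|$. Setting $\rho=r$ proves \eqref{t1} and \eqref{t2}. Taylor's formula gives \eqref{t3}.
\end{proof}

\begin{lemma}\label{l2}
We have $\e(r)\to0$ as $r\to\infty$, and $\int_1^\infty\e(r)^2\,dr/r<\infty$.
\end{lemma}

\begin{proof}
By \eqref{gsmall} and \eqref{fs}, for large $R$ the function $g(\psi)$ is small on the connected set $\{r\ge|t|+R\}$. So $\psi$ stays near $m$ on this set, and $|u|\les|g(\psi)|$ there. The same two inequalities then give, for large $R$ and $r$,
\begin{equation}\label{e0}
\sup_{\rho\ge|t|+R}u(t,\rho)^2\les\E(\vec\psi(0);[R,\infty)),\qquad\e_0(r)^2\les\E(\vec\psi(0);[\tfrac r2,\tfrac{5r}2]).
\end{equation}
Use \eqref{t3} for $|t|\le r/2$. Since all norms on polynomials of degree at most $k$ are equivalent,
\begin{equation}\label{yj}
|y_j(r)|\les\e_0(r)+\e(r)^3,\qquad0\le j\le k.
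\end{equation}
A second use of \eqref{t3} gives
\begin{equation}\label{boot}
\sup_{|t|\le Lr}|u(t,r)|\les L^{k+1}\big(\e_0(r)+\e(r)^3\big).
\end{equation}

Let $\eta(L):=\limsup_{r\to\infty}\sup_{|t|\le Lr}|u(t,r)|$. Since $\limsup\e\le\eta(L)$ and $\e_0\to0$, we have $\eta(L)\le CL^{k+1}\eta(L)^3$. The bound $|\p u|\les1/r$ shows that $\eta$ is continuous in $L$. It also gives $|u(t,r)-u(t,r+R)|\les R/r$, so that $\eta(1)=0$ by \eqref{e0}. Therefore $\eta(L)=0$ for all $L\ge1$, and $\e(r)\to0$.

Now note that $(r/\rho)^{1/4}\e(\rho)\le\e(r)$ for $\rho\ge r$. We insert \eqref{boot} into the definition of $\e(r)$. For large $r$ the cubic term can be absorbed, and \eqref{e0} yields
\[
\e(r)^2\les_L\sup_{\rho\ge r}(r/\rho)^{1/2}\e_0(\rho)^2\les\int_{r/2}^\infty(r/\rho)^{1/2}e(0,\rho)\,\rho\,d\rho.
\]
The right side is integrable against $dr/r$ near infinity, by Fubini's theorem.
\end{proof}

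\begin{proof}[Proof of Proposition~\ref{decay}]
Apply $r^j\p_t^j$ to \eqref{ueq} at $t=0$. By \eqref{t1},
\[
(D-j-k)(D+k-j)y_j=y_{j+2}+O(\e^3),\qquad0\le j\le k.
\]
The function $v_j:=(D+k-j)y_j$ is bounded by Lemma~\ref{smooth}. So we may integrate from infinity:
\begin{equation}\label{vj}
|v_j(r)|\les\int_r^\infty\Big(\frac r\rho\Big)^{j+k}\big(|y_{j+2}(\rho)|+\e(\rho)^3\big)\frac{d\rho}\rho.
\end{equation}
For $j=k$ we have $v_k=Dy_k$. Also $y_{k+2}=O(\e^3)$ by \eqref{t2}, and $y_k\to0$ by \eqref{yj}. Hence
\begin{equation}\label{yk}
|y_k(r)|\les\int_r^\infty\e(\rho)^3\,\frac{d\rho}\rho.
\end{equation}

For $R'\ge R\ge1$, let $\varpi(r):=\min(r,R')^{3/4}$, and set
\begin{gather*}
|y|_*:=\sup_{r\ge R}\varpi|y|,\qquad X:=\sup_{\Gamma_L(R)}\varpi|u|<\infty,\\
\delta:=\sup_{r\ge R}\e^2+\int_R^\infty\e^2\,\frac{dr}r.
\end{gather*}
The constants below do not depend on $R$ or $R'$. Since $\varpi$ is nondecreasing, $|\e|_*\le X$. By \eqref{t2} and \eqref{yk},
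\[
|y_k|_*+|y_{k+1}|_*\les\delta X.
\]
For $j<k$ we integrate outwards:
\[
y_j(r)=\Big(\frac Rr\Big)^{k-j}y_j(R)+\int_R^r\Big(\frac\rho r\Big)^{k-j}v_j(\rho)\,\frac{d\rho}\rho.
\]
Here $k-j\ge1$ and $\varpi(r)\le(r/\rho)^{3/4}\varpi(\rho)$. With \eqref{vj} this gives
\[
|y_j|_*\les R^{3/4}+|v_j|_*\les R^{3/4}+|y_{j+2}|_*+\delta X.
\]
By descending induction, $|y_j|_*\les R^{3/4}+\delta X$ for all $j\le k$. Then \eqref{t3} gives $X\le C_L(R^{3/4}+\delta X)$. By Lemma~\ref{l2} we can fix $R$ so that $C_L\delta\le\frac12$. Letting $R'\to\infty$, we obtain $\e(r)\les_Lr^{-3/4}$. The bound for $r\p u$ follows from \eqref{t1}.
\end{proof}

\subsection{Rigidity argument. Step III: vanishing of the virial}\label{sec:mono}
We continue with $d=2$. Proposition~\ref{decay} gives
\begin{equation}\label{edec}
e\les_Lr^{-7/2}\qquad\text{on }\Gamma_L(1).
\end{equation}
Thus $\int_Ir^2e\,dr<\infty$ at each time, and we can define
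\[
V(t):=\int_I\psi_t\psi_r\,r^2dr.
\]
We claim that $V(t_0)\ge0$ for every $t_0$.

Let $T\le-2|t_0|-8$. For $t\ge t_0$ put $\tau:=t-T$, so that $\tau\ge\max(|t|,8)$. For $r<\tau$ put
\[
\varrho:=\sqrt{\tau^2-r^2},\qquad a:=\frac\tau\varrho-1,\qquad b:=\frac1\varrho.
\]
Then $a_t=-rb_r=-r^2\varrho^{-3}$ and $a_r=-rb_t=\tau r\varrho^{-3}$. Multiply \eqref{en} by $a$ and \eqref{mom} by $b$, and add. Since $e+q=\psi_t^2+\psi_r^2$, we get
\begin{equation}\label{mono}
\p_t\big(a\,re+b\,r^2\psi_t\psi_r\big)-\p_r\big(a\,r\psi_t\psi_r+b\,r^2q\big)=-\frac r{\varrho^3}(\tau\psi_t+r\psi_r)^2\le0.
\end{equation}
Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let
\[
Y_T(t):=\int_I\chi(r/\tau)\big(a\,re+b\,r^2\psi_t\psi_r\big)dr.
\]

We integrate \eqref{mono} against $\chi(r/\tau)$ over $[t_0,t_1]\times I$. If $I=[1,\infty)$, the flux $a\,r\psi_t\psi_r+b\,r^2q$ equals $\frac b2\psi_r^2\ge0$ at $r=1$, which is the favorable sign. If $I=(0,\infty)$, the flux is $O(r^2e)$ for small $r$. Its time integral tends to zero along a sequence $r\to0$, because $\int_{t_0}^{t_1}\!\int_I r^2e\,\frac{dr}r\,dt<\infty$. The derivatives of the cutoff are supported in $\Gamma_4(1)$. So \eqref{edec} gives
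\[
Y_T(t_1)-Y_T(t_0)\le C\int_{t_0}^{t_1}\frac1\tau\int_{\tau/4}^{\tau/2}e\,r\,dr\,dt\le C(t_0-T)^{-3/2},
\]
with $C$ independent of $T$ and $t_1$.

On the support of the cutoff, $a\les(r/\tau)^2$ and $br\les r/\tau$. For small $\delta>0$, the bound on the energy and \eqref{edec} with $L=1/\delta$ therefore give
\[
|Y_T(t_1)|\le C\delta+C_\delta(t_1-T)^{-3/2}.
\]
So $Y_T(t_1)\to0$ as $t_1\to\infty$, and
\[
(t_0-T)\,Y_T(t_0)\ge-C(t_0-T)^{-1/2}.
\]
Now let $T\to-\infty$. At $t=t_0$ we have $\tau a\to0$ and $\tau b\to1$ pointwise, while $\tau a\les r$ and $\tau b\les1$ on the support of the cutoff. By dominated convergence the left side tends to $V(t_0)$. This proves the claim.

The claim also applies to $\psi(-t,r)$, so $V\equiv0$. Finally, integrate \eqref{mom} over $[t_0,t_1]\times I$. The flux at the inner end is treated as above, and the flux at infinity vanishes by \eqref{edec}. We obtain
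\[
\int_{t_0}^{t_1}\!\!\int_I\psi_t^2\,r\,dr\,dt\le V(t_0)-V(t_1)=0.
\]
This completes the proof of Theorem~\ref{rigid}.\qed

\section{Proof of Theorem~\ref{main}}\label{sec:pf}

By Theorem~\ref{rigid}, every limit in Proposition~\ref{cpt} is stationary. Let $Q_0:=Q$ if $d\ge3$, and $Q_0:=0$ if $d=2$. Taking $\mu_n\equiv1$ and using the uniqueness statements in Section~\ref{sec:hm}, we find
\begin{equation}\label{loc}
\|\vec\psi(t)-(Q_0,0)\|_{\HH([1,K])}\to0\quad\text{as }t\to\infty,\ \text{for each }K.
\end{equation}

\subsection{The exterior region}
Let $\mu_n\to\infty$ and $t_n=0$. Since $u(0,r)\to0$ as $r\to\infty$, the limit vanishes at $t=0$. Being stationary, it vanishes identically. Hence
\begin{equation}\label{cone}
\lim_{R\to\infty}\ \sup_{\Gamma_L(R)}|u|=0\qquad\text{for each finite }L.
\end{equation}
Let $\fy_L$ be given by Lemma~\ref{free} with $G=G_+$, and let $0<\delta<1$. By \eqref{cone}, \eqref{zeq} and \eqref{rad}, we have uniformly for $r\ge\delta t$, as $t\to\infty$,
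\[
r^{\frac{d-1}2}(\psi_t\mp\psi_r)=G_\pm(t\mp r)+o(r^{-1/2}),\qquad r^{\frac{d-3}2}(\psi-m)=o(r^{-1/2}).
\]
The error terms tend to zero in $L^2([\delta t,2t],dr)$, and so does $G_-(t+r)$. On $[2t,\infty)$ the energy of $\psi$ tends to zero by \eqref{fs}. It controls the $\HH$ norm of $\vec\psi-(m,0)$ there, by \eqref{cone}. With Lemma~\ref{free} we conclude that
\begin{equation}\label{out}
\|\vec\psi(t)-(m,0)-\vec\fy_L(t)\|_{\HH([\delta t,\infty))}\to0,\qquad\|\vec\fy_L(t)\|_{\HH([1,\delta t])}\to0.
\end{equation}
By conservation of energy, for every $\delta\in(0,1)$,
\begin{equation}\label{Estar}
\lim_{t\to\infty}\E(\vec\psi(t);[1,\delta t])=\E_*:=\E-\tfrac14\|G_+\|_2^2.
\end{equation}

\subsection{Extraction of the bubbles}
Let $d=2$ and $t_n\to\infty$. Suppose that $|g(\psi(t_n,r_n))|\ge c>0$. Then $r_n\to\infty$ by \eqref{loc}, and $r_n/t_n\to0$ by \eqref{cone}. Apply Proposition~\ref{cpt} with $\mu_n=r_n$. Along a subsequence, the rescaled solution at time $t_n$ converges to a dilate of a bubble, locally uniformly and locally in energy.

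The range of $\psi$ is bounded, so the energies of the bubbles that arise are bounded below. Hence only finitely many mutually separated scales can be extracted. After passing to a subsequence, we obtain a maximal family
\[
1\ll\la_{1,n}\ll\dots\ll\la_{N,n}\ll t_n
\]
with limiting bubbles $Q_1,\dots,Q_N$. By maximality, $|g(\psi(t_n,\cdot))|$ is uniformly small outside the intervals $[\la_{j,n}/K,K\la_{j,n}]$, if first $K$ and then $n$ is large. On each complementary interval, $\psi(t_n,\cdot)$ therefore stays near a single zero of $g$. It follows that $Q_j$ joins $m_{j-1}$ to $m_j$, where $m_0=0$ and $m_N=m$, and that
\begin{equation}\label{unif}
\Big\|\psi(t_n)-\sum_{j=1}^N\big(Q_j(\cdot/\la_{j,n})-m_{j-1}\big)\Big\|_{L^\infty}\to0.
\end{equation}

We next show that $(m_0,\dots,m_N)$ does not depend on the sequence. Fix $\delta_0>0$ much smaller than the gaps between the zeros of $g$ near the range of $\psi$. Given a continuous function on $[1,\infty)$, list in order the zeros whose $\delta_0$-neighborhoods it visits, and delete consecutive repetitions. Call this list its \emph{itinerary}. Bubbles are monotone. So by \eqref{unif}, for large $n$ every continuous function within $\delta_0/4$ of $\psi(t_n)$ has the itinerary $(m_0,\dots,m_N)$. The map $t\mapsto\psi(t)$ is continuous in $L^\infty$, and the original sequence $t_n$ was arbitrary. Hence the itinerary of $\psi(t)$ is locally constant for large $t$, and so it is eventually constant. Thus $N$, the $m_j$ and the $Q_j$ are fixed.

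Let $\la_j(t)$ be the first radius at which $\psi(t,\cdot)=\frac12(m_{j-1}+m_j)$ after its itinerary has reached the entry with index $j-1$. In \eqref{unif} we have $\la_j(t_n)/\la_{j,n}\to1$. Consequently, as $t\to\infty$, we have $1\ll\la_1\ll\dots\ll\la_N\ll t$ and
\begin{equation}\label{win}
\|\vec\psi(t)-(Q_j(\cdot/\la_j(t)),0)\|_{\HH([\la_j/K,K\la_j])}\to0\quad\text{for each }K.
\end{equation}
Since all limits in Proposition~\ref{cpt} are stationary, $\|\psi(t')-\psi(t)\|_{L^\infty}\to0$ uniformly for $|t'-t|\le1$. By \eqref{unif}, $\la_j(t')/\la_j(t)\to1$ for such $t'$. So we may make $\la_j$ continuous by interpolating linearly between integer times.

For $d\ge3$ we set $N=0$. In all dimensions let
\[
\Omega_K(t):=[K,t/2]\setminus\bigcup_{j=1}^N[\la_j(t)/K,K\la_j(t)].
\]
By \eqref{unif} if $d=2$, and by \eqref{strauss} if $d\ge3$,
\begin{equation}\label{neck}
\lim_{K\to\infty}\limsup_{t\to\infty}\ \sup_{\Omega_K(t)}|g(\psi(t))|=0.
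\end{equation}

\subsection{No energy remains between the bubbles}\label{sec:neck}
By \eqref{loc}, \eqref{Estar} and \eqref{win},
\begin{equation}\label{defect}
\lim_{K\to\infty}\lim_{t\to\infty}\E(\vec\psi(t);\Omega_K(t))=\Delta:=\E_*-\sum_{j=0}^N\E(Q_j,0),
\end{equation}
where the energy of a bubble is taken on $(0,\infty)$. We show that $\Delta=0$.

Let $h:=\frac{d-1}2gg'$. Multiplying \eqref{wm} by $r^{d-1}h(\psi)$ and adding \eqref{mom}, we get
\[
\p_tP=\p_r\FF-r^{d-1}\tilde e,
\]
where
\begin{gather*}
P:=r^d\psi_t\psi_r+r^{d-1}\psi_th(\psi),\qquad\FF:=r^dq+r^{d-1}\psi_rh(\psi),\\
\tilde e:=\Big(\frac d2-h'\Big)\psi_t^2+\Big(h'-\frac{d-2}2\Big)\psi_r^2+\frac{hf-(d-2)F}{r^2}.
\end{gather*}
By (G1), $h'=\frac{d-1}2+O(|g|)$ and $hf=(d-1)F\,(1+O(|g|))$ on the range of $\psi$. Thus
\[
|\tilde e-e|\les|g(\psi)|\,e,\qquad|P|+|\FF|\les r^de.
\]

Take $\chi$ as in Section~\ref{sec:mono}. Let $\chi_0(r):=1-\chi(r/8)$ and
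\[
\Pi(t):=\int_1^\infty\chi_0(r)\chi(r/t)P\,dr.
\]
By \eqref{Estar}, the energy in $[\delta t,t/2]$ tends to zero for each $\delta$. So $\Pi(t)=o(t)$, and
\[
\Pi'(t)=-\int\chi_0'\FF\,dr-\int\chi_0(r)\chi(r/t)\,\tilde e\,r^{d-1}dr+o(1).
\]
We split the range of integration into $[1,K]$, the intervals $[\la_j/K,K\la_j]$, and $\Omega_K(t)$. For a stationary solution, $r^{d-1}\tilde e=\p_r\FF$. By \eqref{loc} and \eqref{win}, the contributions of the first two parts converge as $t\to\infty$ to
\[
-\FF(Q_0)\big|_{r=K}-\sum_{j=1}^N\FF(Q_j)\Big|_{r=1/K}^{r=K}.
\]
This tends to zero as $K\to\infty$. By \eqref{neck} and \eqref{defect}, the contribution of $\Omega_K(t)$ tends to $-\Delta$ as $t\to\infty$ and then $K\to\infty$. Hence $\Pi'(t)\to-\Delta$. Since $\Pi(t)=o(t)$, we have $\Delta=0$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal Q(t):=Q_0+\sum_{j=1}^N(Q_j(\cdot/\la_j(t))-m_{j-1})$. We estimate $\vec\psi-(\mathcal Q,0)-\vec\fy_L$ in $\HH$. On $[t/2,\infty)$ it tends to zero by \eqref{out}, since $\la_N\ll t$. On $[1,t/2]$ the term $\vec\fy_L$ tends to zero, again by \eqref{out}. On $[1,K]$ and on the intervals $[\la_j/K,K\la_j]$ we use \eqref{loc}, \eqref{win} and the separation of the scales.

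On each component of $\Omega_K(t)$, both $\psi$ and $\mathcal Q$ are close to the same zero $m'$ of $g$. There the squared $\HH$ norm of $\vec\psi-(m',0)$ is bounded by a multiple of the energy, which is small because $\Delta=0$. The $\HH$ norm of $(\mathcal Q-m',0)$ is small there because each $Q_j$ converges to its end values at a power rate. Letting $t\to\infty$ and then $K\to\infty$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{quant}}\label{sec:q}

In this section $d\ge3$, $g$ is periodic, and all constants depend only on $d,\ell,g$. They do not depend on $m$, because there are finitely many zeros of $g$ modulo the period. Let $\gamma:=\|G_+\|_2+\|G_-\|_2$. The identity $\Delta=0$, applied in both time directions, gives
\begin{equation}\label{gam}
\gamma^2=16\big(\E-\E(Q,0)\big).
\end{equation}
Let $\eta>0$ be a small constant. By \eqref{strauss} there is $R\ge1$ with $R\le C_\eta(1+\E)^{1/(d-2)}$ such that $|\psi-m|+|Q-m|\le\eta$ for $r\ge R$.

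Fix $T\ge1$. For functions of $t$ we use the translation invariant norm
\[
\|v\|:=\sup_{a\in\R}\|v\|_{L^2([a,a+T])}.
\]
We write $v(r)$ for $v(\cdot,r)$, and $*$ denotes convolution in $t$. Let
\[
w:=r^{\frac{d-1}2}(\psi-Q),\qquad Z:=\sup_{r\ge1}\|w_t(r)\|,\qquad W:=\sup_{r\ge1}r^{-1}\|w(r)\|.
\]
Both $Z$ and $W$ are finite, by \eqref{rad} and \eqref{strauss}. Note that $w_t=z_t$. Since $f'$ is bounded,
\begin{equation}\label{Ht}
\|H_t(r)\|\le Cr^{-2}\|z_t(r)\|,\qquad r\ge1.
\end{equation}
Fix an integer $J\ge k^2+2$. Choose $\zeta\in C_c^\infty((-1,1))$ with integral $1$ whose moments of orders $1,\dots,J-1$ vanish, and put $\zeta_{(h)}(t):=h^{-1}\zeta(t/h)$.

\subsection{Control of the time derivative}
For $h>0$ define the seminorm
\[
[v]_h:=\|v-\zeta_{(h)}*v\|+h^J\|\p_t^J(\zeta_{(h)}*v)\|.
\]
It is translation invariant and obeys Minkowski's integral inequality. By Taylor's formula,
\begin{equation}\label{p1}
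[v]_h\le C\min\big(\|v\|,\ h\|v'\|,\ h^J\|v^{(J)}\|\big).
\end{equation}
For $K\ge1$, the function $v-\zeta_{(Kh)}*v$ is the convolution of $v'$ with a kernel of $L^1$ norm at most $CKh$. Applying \eqref{p1} to $\zeta_{(Kh)}*v$, we get
\begin{equation}\label{p2}
[v]_h\le CKh\,[v']_h+CK^{-J}[v]_{Kh}.
\end{equation}

We also need the estimate
\begin{equation}\label{p3}
[\NN_0(v)]_h\le C\eta^2[v]_h\qquad\text{if }\|v\|_{L^\infty}\le\eta\le1.
\end{equation}
To prove it, let $v_1:=\zeta_{(h)}*v$. Then $\|\NN_0(v)-\NN_0(v_1)\|\le C\eta^2\|v-v_1\|$. Let $\mathsf M$ be the Hardy--Littlewood maximal function. For $1\le i\le J$, Taylor's formula gives
\[
|v_1^{(i)}|\le C\big(\eta s^{-i}+s^{J-i}\,\mathsf Mv_1^{(J)}\big)\qquad\text{for all }s>0.
\]
So $|v_1^{(i)}|\le C\eta^{1-i/J}(\mathsf Mv_1^{(J)})^{i/J}$, as in \cite{MS}. Since $\NN_0$ vanishes to third order, the chain rule gives $|\p_t^J\NN_0(v_1)|\le C\eta^2\,\mathsf Mv_1^{(J)}$. Finally, $\mathsf M$ is bounded for the norm $\|\cdot\|$, uniformly in $T$. Indeed, one uses the $L^2$ bound for the part of a function $\xi$ within distance $T$ of a given window, and averages of $|\xi|$ over intervals longer than $T$ are at most $CT^{-1/2}\|\xi\|$. Now \eqref{p3} follows from \eqref{p1}.

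\begin{lemma}\label{hi}
For $0<\theta\le1$ we have $Z\le CR^C(\theta^{-C}\gamma+\theta W)$.
\end{lemma}

\begin{proof}
For small $\eta$, \eqref{p3} gives $[H(r)]_h\le k^2r^{-2}[z(r)]_h$ when $r\ge R$. So \eqref{rad} yields
\begin{equation}\label{q1}
[\p z(r)]_h\le C\gamma+k^2\int_r^\infty[z(\rho)]_h\,\frac{d\rho}{\rho^2},\qquad r\ge R.
\end{equation}
For $R\le r\le r_1$, integrating the bound for $z_r$ over $[r,r_1]$ gives
\[
[z(r)]_h\le C\Big(\gamma r_1+\sup_{\rho\ge r_1}[z(\rho)]_h\Big)+k^2\int_r^{r_1}[z(\rho)]_h\,\frac{d\rho}\rho.
\]
By Gronwall's inequality,
\begin{equation}\label{q2}
[z(r)]_h\le C\Big(\frac{r_1}r\Big)^{k^2}\Big(\gamma r_1+\sup_{\rho\ge r_1}[z(\rho)]_h\Big).
\end{equation}

For $A\ge1$ and $h\ge R$, let $\Phi(h):=h^{-1}\sup_{r\ge Ah}[z(r)]_h$. By \eqref{p1}, $\Phi\le CZ<\infty$. Apply \eqref{p2} to $z(r)$ with $r\ge Ah$. Estimate the first term by \eqref{q1}. Estimate the second by \eqref{q2}, with $Kh$ in place of $h$ and $r_1=AKh$. This gives
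\[
\Phi(h)\le C(K+A)\gamma+CKA^{-1}\Phi(h)+CK^{k^2+1-J}\Phi(Kh).
\]
We fix first $K$ and then $A$ so that the last two coefficients are at most $\frac14$. Taking the supremum over $h\ge R$ gives $\Phi\le C\gamma$. By \eqref{q2} again,
\[
[z(\rho)]_h\le C\gamma h\max(1,h/\rho)^{k^2},\qquad\rho,h\ge R.
\]
For $r\ge R$ we choose $h=r/\theta$ and use \eqref{q1}:
\begin{equation}\label{far}
\|z_t(r)\|\le[z_t(r)]_h+\|\zeta_{(h)}'*w(r)\|\le C\theta^{-k^2-1}\gamma+C\theta W.
\end{equation}

It remains to treat $1\le r\le R$. By \eqref{rad}, $2z_t=G_+(t-r)+G_-(t+r)-\mathcal I$, where
\[
\mathcal I(t,r):=\int_r^\infty\big(H(t+\rho-r,\rho)-H(t-\rho+r,\rho)\big)d\rho.
\]
Comparing the time shifts in the two integrals, we find
\[
\|\mathcal I(r)-\mathcal I(R)\|\le2\int_r^R\rho\|H_t(\rho)\|\,d\rho+2R\int_R^\infty\|H_t(\rho)\|\,d\rho.
\]
Together with \eqref{Ht}, this gives
\[
\|z_t(r)\|\le C\gamma+C\sup_{\rho\ge R}\|z_t(\rho)\|+C\int_r^R\|z_t(\rho)\|\,\frac{d\rho}\rho.
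\]
Gronwall's inequality and \eqref{far} complete the proof.
\end{proof}

\subsection{A nonlinear elliptic estimate}
We now use the function $p$ of Lemma~\ref{hm} to factor the stationary equation, in the manner of Bogomolny. Since $p^2\ge\kappa g^2$, we have $|p'+d-2|=|f/p|\le\sqrt\kappa\,\|g'\|_\infty$. So $p'$ is bounded on $\R$.

\begin{lemma}\label{lo}
We have $W+\sup_{r\ge1}\|w_r(r)\|\le CR^C(Z+\gamma)$.
\end{lemma}

\begin{proof}
Let $\beta:=(3-d)/2\le0$, so that $r\|\psi_t(r)\|\le r^\beta Z$. Put $\bar\psi(r):=\zeta_{(r)}*\psi(r)$. Convolving \eqref{wm} with $\zeta_{(r)}$ gives
\[
D^2\bar\psi+(d-2)D\bar\psi-f(\bar\psi)=S_0+DS_1,
\]
where $S_1:=2(D\zeta_{(r)})*\psi$ and
\[
S_0:=r^2\zeta_{(r)}'*\psi_t+\big((d-2)D\zeta_{(r)}-D^2\zeta_{(r)}\big)*\psi+\zeta_{(r)}*f(\psi)-f(\bar\psi).
\]
The kernels $D\zeta_{(r)}$ and $D^2\zeta_{(r)}$ have integral zero, support in $[-r,r]$ and bounded $L^1$ norm. Since $f$ is Lipschitz, it follows that
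\[
\|S_0(r)\|+\|S_1(r)\|+\|\psi(r)-\bar\psi(r)\|\le Cr^\beta Z.
\]

Let $b:=D\bar\psi-p(\bar\psi)-S_1$ and $a:=d-2+p'(\bar\psi)$. The equation for $p$ gives
\[
Db+ab=S_0-aS_1.
\]
The function $a$ is bounded. For small $\eta$ and $r\ge R$ it satisfies $a\le-\ell+\frac14\le-\frac34$. Hence
\[
\exp\int_r^\rho a\,\frac{dr'}{r'}\le CR^C(r/\rho)^{3/4},\qquad1\le r\le\rho.
\]
For fixed $t$, the function $b$ is bounded in $r$ by \eqref{rad} and \eqref{strauss}. So we may integrate its equation from infinity, and we get $\|b(r)\|\le CR^Cr^\beta Z$.

Next, since $DQ=p(Q)$,
\[
D(\bar\psi-Q)=\tilde a\,(\bar\psi-Q)+b+S_1,\qquad(\bar\psi-Q)|_{r=1}=0,
\]
where $\tilde a$ is a difference quotient of $p$. It is bounded, and $\tilde a\le-(d-2)$ for $r\ge R$. Integrating from $r=1$ and using $d-2+\beta>0$, we get
\[
\|\bar\psi(r)-Q(r)\|\le CR^CZ\int_1^r\Big(\frac\rho r\Big)^{d-2}\rho^\beta\,\frac{d\rho}\rho\le CR^Cr^\beta Z.
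\]
This proves $W\le CR^CZ$.

The last equation gives the same bound for $D(\bar\psi-Q)$, and hence for
\[
\zeta_{(r)}*D(\psi-Q)=D(\bar\psi-Q)-\tfrac12S_1.
\]
Thus $\|\zeta_{(r)}*w_r(r)\|\le CR^CZ$. Finally, $w_r-z_r$ does not depend on $t$. So \eqref{rad} and \eqref{Ht} give
\[
\|w_r(r)-\zeta_{(r)}*w_r(r)\|\le C\gamma+Cr\int_r^\infty\|H_t(\rho)\|\,d\rho\le C(\gamma+Z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quant}]
Insert Lemma~\ref{lo} into Lemma~\ref{hi}, and take $\theta=cR^{-C'}$ with $c$ small and $C'$ large. Since $Z<\infty$, the term containing $Z$ can be absorbed. We obtain
\[
Z+W+\sup_{r\ge1}\|w_r(r)\|\le CR^{C''}\gamma,
\]
with constants independent of $T$. Let $T\to\infty$, and use \eqref{gam} and $R\le C(1+\E)^{1/(d-2)}$.
\end{proof}

\end{document}
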